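\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathcal N}
\newcommand{\B}{\mathbf B}
\newcommand{\ii}{\mathbf i}
\newcommand{\jj}{\mathbf j}
\newcommand{\kk}{\mathbf k}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title{Heilbronn's triangle problem in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every $d\ge2$ we find $c_d>0$ such that among any $n$ points of $[0,1]^d$ there are three spanning a triangle of area
$$O_d\big(n^{-2/d-c_d}\big).$$
\end{abstract}
\maketitle

\section{Introduction}\label{s1}
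For $d\ge2$ and $n\ge3$, let
\[\Delta_d(n)=\sup_{\substack{P\subset[0,1]^d\\ \#P=n}}\ \min_{\substack{p,q,r\in P\\ \text{distinct}}}\operatorname{area}(pqr).\]
In the late 1940s, Heilbronn asked how fast $\Delta_2(n)$ decays. Some three of the points lie in a cube of side $O(n^{-1/d})$, which gives the packing bound $\Delta_d(n)\lesssim n^{-2/d}$. In the plane this was improved by Roth \cite{R51,R72}, Schmidt \cite{S}, Koml\'os, Pintz and Szemer\'edi \cite{KPS81}, and Cohen, Pohoata and Zakharov \cite{CPZ23,CPZ25}, who reached $n^{-7/6+o(1)}$. The lower bound $n^{-2}\log n$ of \cite{KPS82} was recently improved by a small power of $n$ in \cite{OH}.

Much less is known when $d\ge3$. Lefmann \cite{L} showed that $\Delta_d(n)\gtrsim(n^{-2}\log n)^{1/(d-1)}$, and Zakharov \cite{Z} obtained upper bounds for simplices with more vertices. For triangles, the packing bound stood until Maldague, Wang and Zakharov \cite{MWZ} proved that $\Delta_3(n)\lesssim n^{-2/3-c}$. Their argument depends on a numerical coincidence in $\R^3$, and we know of no improvement of the packing bound in the literature for $d\ge4$. We obtain a power saving in every dimension.

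\begin{theorem}\label{t1}
For every $d\ge2$ there is $c_d>0$ such that $\Delta_d(n)\lesssim n^{-2/d-c_d}$.
\end{theorem}

As in \cite{CPZ25,MWZ}, this follows from a bound for the minimal distance problem for points and lines.

\begin{theorem}\label{t2}
For every $d\ge2$ there is $\gamma_d>0$ with the following property. Let $0<\delta\le1$, let $p_1,\dots,p_n\in[0,1]^d$, and let $\ell_i$ be a line through $p_i$. If $\dist(p_i,\ell_j)\ge\delta$ whenever $i\ne j$, then
\[n\lesssim\delta^{-d+\gamma_d}.\]
\end{theorem}

In the plane one can take any $\gamma_2<1/2$ by \cite{CPZ25}, and Pohoata \cite{P} showed that $1/2$ cannot be exceeded. See \cite{HPVZ} for constructions in higher dimensions. The case $d=3$ is the main result of \cite{MWZ}, where $d=4$ is posed as an open problem. Our exponents are very small, and we do not try to compute them.

The power savings cited above for triangles use the high-low method, which goes back to Roth \cite{R72} and was developed by Guth, Solomon and Wang \cite{GSW}. One finds many incidences at a coarse scale and shows that they persist at scale $\delta$. For $n\approx\delta^{-d}$, the standard bound for the squared relative error is $\delta^{3-d}$; see \cite[Section 2.3]{MWZ}. This is borderline for $d=3$ and loses a full power for $d\ge4$.

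We therefore use the high-low method only to show that lines with nearly the same direction lie in a sparse set. The main work is to rule this out. We enlarge the sparse set slightly, so that it contains a flat $2$-dimensional disc around almost every point $p_i$, then a $3$-dimensional disc, and finally a ball. Each enlargement is possible because the theorem in lower dimensions prevents too many points from sharing a disc. At a well chosen scale, so many balls cannot fit in a sparse set. The discs play the role of the grains in the Kakeya problem \cite{KLT}, but we need them at the prescribed points $p_i$, and not merely at typical points of the lines.

The enlargements are sublevel sets of a solution of a quaternionic Monge--Amp\`ere equation. The use of this equation in such problems is due to OpenAI's proof of the local smoothing conjecture \cite{OLS}; see also the exposition \cite{W}. We claim no novelty for the resulting Nikodym-type estimate, Lemma \ref{nik}. We prove it from the results of Alesker \cite{A1,A2} and Zhu \cite{Zhu}, so no statement of \cite{OLS} is assumed. Our additional ingredient is Lemma \ref{strip}: apart from a controlled number of bad lines, every line in a set can be widened to a flat strip at a logarithmic cost in volume.

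Section \ref{s2} derives both theorems from two propositions, which are proved in Sections \ref{s3} and \ref{s4}. All the potential theory is in Section \ref{s5}, where Lemmas \ref{nik} and \ref{strip} are proved.

\textbf{Notation.} The letters $c,C$ denote positive constants depending only on $d$, and $A\lesssim B$ means $A\le CB$. An $r$-cube is a half-open cube of the grid $r\mathbb Z^d$. We write $\N(E)$ for the number of $1$-cubes meeting $E$, $|E|$ for Lebesgue measure, and $B(x,r)$ for a closed ball. Thickening $E$ by $O(1)$ changes $\N(E)$ by a bounded factor. Spheres carry their invariant probability measures, and $\E$ denotes expectation.

\section{Reductions and the two main propositions}\label{s2}
A \emph{configuration} is a finite set $P\subset\R^d$ together with lines $\ell_p=p+\R v_p$, $|v_p|=1$, such that $\dist(p',\ell_p)\ge1$ for distinct $p,p'\in P$. In particular $P$ is $1$-separated. After rescaling, Theorem \ref{t2} says that
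\begin{equation}\label{PL}
\#P\lesssim D^{d-\gamma_d}\quad\text{for every configuration }P\subset[0,D]^d,\ D\ge1.
\end{equation}
This holds for $d=1$ with $\gamma_1=1$. We argue by induction, so fix $d\ge2$ and $\gamma\in(0,1]$ such that \eqref{PL} holds with saving $\gamma$ in all lower dimensions. The induction hypothesis enters through the next lemma, whose three-dimensional analogue is used in \cite{MWZ}.

\begin{lemma}\label{slab}
Let $P$ be a configuration, let $\Pi$ be an affine $k$-plane with $1\le k<d$, and let $r,C_1\ge1$. A ball of radius $C_1r$ contains $O_{C_1}(r^{k-\gamma})$ points $p\in P$ with $\dist(p,\Pi)\le C_1$ and $\angle(\ell_p,\Pi)\le C_1/r$.
\end{lemma}
\begin{proof}
We may assume that $r$ is large in terms of $C_1$. Split the points into $O_{C_1}(1)$ classes of diameter at most $r/(100C_1)$, in each of which the components normal to $\Pi$ differ by at most $1/4$. Let $\pi$ be the orthogonal projection onto $\Pi$. Suppose that $p,p'$ are in one class and $|\pi(p')-\pi(p+sv_p)|<1/4$. Then $|s|\le r/(4C_1)$, so the normal component of $p'-p-sv_p$ has length at most $1/2$. This forces $p=p'$. Hence the projection of each class, dilated by $4$, is a configuration in $\Pi$, and \eqref{PL} applies.
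\end{proof}

From now on $M$ is a power of two, sufficiently large in terms of all fixed parameters. The scale $L$ always satisfies $M\le L\le M^{\log M}$, so that powers of $\log L$ are $M^{o(1)}$. Put
\[\B=[-2L,2L]^d,\qquad T_p=p+[-L,L]v_p.\]
Partition $S^{d-1}$ into $O(M^{d-1})$ sets $\theta$ of diameter at most $1/M$, and fix $v_\theta\in\theta$. Let $\theta(p)$ be the set containing $v_p$, and let $P_\theta=\{p\in P:v_p\in\theta\}$.

For a configuration $P^0\subset[0,L)^d$, define $\sigma_\theta=L^{-d}\#P^0_\theta$. For every unit vector $\xi$,
\begin{equation}\label{sigma}
\sum_\theta\sigma_\theta\lesssim1,\qquad\sum_{\theta:\,|\xi\cdot v_\theta|\le M^{-1/8}}\sigma_\theta\lesssim M^{-\gamma/8}.
\end{equation}
For the second bound, cover $[0,L)^d$ by boxes with one side of length $1$ parallel to $\xi$ and the other sides of length $M^{1/8}$, and apply Lemma \ref{slab} with $k=d-1$.

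Let $0<\eta<1/100$, and let $r,L$ be powers of $M$ with $1\le r\le L/M$. We call a subset $P\subset P^0$ \emph{balanced at scale $r$} if $\#P\ge M^{-2\eta}L^d$ and
\begin{equation}\label{bal}
\#(P_\theta\cap G)\le M^\eta\sigma_\theta|G|
\end{equation}
for every $\theta$ and every finite union $G$ of $r$-cubes.

The first proposition puts the lines of a balanced set into sparse sets. The second shows that these sets can be enlarged to contain balls.

\begin{prop}\label{p1}
If $P$ is balanced, there are compact sets $E_\theta\subset\B$ such that $T_p\subset E_{\theta(p)}$ for at least half of the points $p\in P$, and
\[\sum_\theta\sigma_\theta\N(E_\theta)\le M^{C\eta-\gamma/8}L^d.\]
\end{prop}

\begin{prop}\label{p2}
For all $a\ge1$ and $\eta>0$ there is an integer $a'=a'(a,\eta)>a$ such that the following holds with $L=M^{a'}$. Let $P\subset[0,L)^d$ be a configuration, and let $E\subset\B$ be a compact set containing every $T_p$. Then there is a set $E'$ with $\N(E')\le M^\eta\N(E)$ such that $B(p,M^a)\subset E'$ for all but at most $M^{-a}L^d$ points $p\in P$.
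\end{prop}

\begin{proof}[Proof of Theorem \ref{t2}]
Let $\eta>0$ be small in terms of $d$ and $\gamma$. Put
\[J=\lceil(d+2)/\eta\rceil,\qquad a_0=d+1,\qquad a_{j+1}=a'(a_j+1,\eta).\]
For large $D$, let $M$ be the largest power of two with $M^{a_J}\le D$, and write $r_j=M^{a_j}$. We claim that no configuration $X\subset[0,D]^d$ has $\#X\ge M^{-\eta}D^d$. This gives \eqref{PL} with $\gamma_d=\eta/a_J$.

Suppose that $X$ is such a configuration. We first pigeonhole a scale at which the distribution of directions is stable, as in \cite{CPZ25,MWZ}. Let $Q_j(p)$ be the $r_j$-cube containing $p$, and let
\[\rho_j(p)=r_j^{-d}\,\#\big(X_{\theta(p)}\cap Q_j(p)\big)\lesssim1.\]
Only $O(M^{-2}D^d)$ points have $\rho_J(p)\le M^{-d-1}$. Every other point satisfies $\rho_j(p)\le M^\eta\rho_{j+1}(p)$ for some $j<J$, since otherwise $\rho_0(p)\ge M$. So there are an index $j$ and a cube $Q$ of the grid of side $L=r_{j+1}$ such that the set $P$ of points of $X\cap Q$ satisfying this inequality has at least $M^{-2\eta}L^d$ elements. Translate $Q$ to $[0,L)^d$ and take $P^0=X\cap Q$. Then $P$ is balanced at scale $r=r_j$.

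Let $E_\theta$ be given by Proposition \ref{p1}. For each $\theta$, apply Proposition \ref{p2} with $a=a_j+1$ to $E_\theta$ and the points $p\in P_\theta$ with $T_p\subset E_\theta$. For all but $M^{-d-2}L^d$ of these points, the $r$-cube containing $p$ lies in $E'_\theta$. By \eqref{bal},
\[M^{-2\eta}L^d\lesssim M^{-3}L^d+\sum_\theta M^\eta\sigma_\theta\N(E'_\theta)
\lesssim\big(M^{-3}+M^{C\eta-\gamma/8}\big)L^d.\]
As $C$ does not depend on $\eta$, this is false when $\eta$ is small and $M$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
This deduction is from \cite{CPZ25,MWZ}. By repeated pigeonholing, $n$ points of $[0,1]^d$ contain $\gtrsim n$ disjoint pairs $\{p_i,q_i\}$ with $|p_i-q_i|\lesssim n^{-1/d}$. Let $\ell_i$ be the line through $p_i$ and $q_i$. For large $n$, Theorem \ref{t2} gives $i\ne j$ with $\dist(p_i,\ell_j)\lesssim n^{-1/(d-\gamma_d)}$. The triangle $p_ip_jq_j$ has area $O(n^{-1/d-1/(d-\gamma_d)})$.
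\end{proof}

\section{Proof of Proposition \ref{p1}}\label{s3}
We need the following Nikodym-type estimate, which is proved in Section \ref{s5}. We say that $E$ has \emph{density at least $\lambda$} in a $j$-dimensional convex set $S$ if $\mathcal H^j(E\cap S)\ge\lambda\mathcal H^j(S)$.

\begin{lemma}\label{nik}
Let $E\subset\B$ be compact and $0<\lambda\le1$. There is a compact set $E^\lambda\subset\B$ with
\[\N(E^\lambda)\le(\lambda^{-1}\log L)^C\N(E)\]
that contains every compact convex set $S\subset\B$, of any positive dimension, in which $E$ has density at least $\lambda$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p1}]
Define
\[f(x)=\sum_{p\in P}\big(\tfrac12-|x-p|\big)_+,\qquad A_pg=\frac1{2L}\int_{-L}^Lg(p+sv_p)\,ds.\]
The function $f$ is $1$-Lipschitz, $0\le f\le1$, and $\|f\|_2^2\lesssim L^d$. The line $\ell_p$ meets only its own bump, so $A_pf\le1/L$. Let $f_w$ be the convolution of $f$ with the Gaussian density of covariance $w^2I$, and put $W=L/M$.

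\emph{The coarse scale.} We claim that at least half of the points of $P$ satisfy
\begin{equation}\label{coarse}
A_pf_W\ge M^{-8\eta}.
\end{equation}
Call a $W$-cube full if it contains at least $M^{-3\eta}W^d$ points of $P$, and let $G$ be the union of the full cubes. At most $M^{-3\eta}L^d$ points of $P$ lie outside $G$. Also $f_W\gtrsim M^{-3\eta}$ within distance $2dW$ of $G$.

Let $G_\theta$ be the union of the full cubes that contain a point $p\in P_\theta$ violating \eqref{coarse}. If $x$ lies in the cube of such a point $p$, then $x+sv_\theta$ is within $2dW$ of $p+sv_p$ for $|s|\le L$. Hence
\[|\{s\in[-L,L]:x+sv_\theta\in G\}|\lesssim M^{-5\eta}L\qquad(x\in G_\theta).\]
It follows that every line parallel to $v_\theta$ meets $G_\theta$ in length $O(M^{-5\eta}L)$, so $|G_\theta|\lesssim M^{-5\eta}L^d$. Each $W$-cube is a union of $r$-cubes. By \eqref{sigma} and \eqref{bal}, only $O(M^{-4\eta}L^d)$ points of $P\cap G$ violate \eqref{coarse}. This proves the claim.

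\emph{The fine scales.} For dyadic $w$ with $1/M\le w<W$, put
\[g_w=f_w-f_{2w},\qquad g_{w,\theta}(x)=\E\,g_w(x+M^{1/2}w\,\omega v_\theta),\qquad h_\theta=\sum_wg_{w,\theta},\]
where $\omega$ is a standard real Gaussian variable. We have $|g_w|\le1$ and $|\nabla g_w|\lesssim\min(1,1/w)$. For $p\in P_\theta$, replacing $v_\theta$ by $v_p$ changes $g_{w,\theta}$ by $O(M^{-1/2})$. Translating $g_w$ by $sv_p$ changes $A_pg_w$ by at most $|s|/L$. Therefore
\[|A_pg_w-A_pg_{w,\theta}|\lesssim M^{-1/2}.\]
The $O(\log L)$ functions $g_w$ add up to $f_{1/M}-f_W$, and $|f-f_{1/M}|\lesssim1/M$. So \eqref{coarse} implies $|A_ph_\theta|\ge\frac12M^{-8\eta}$. Since $|h_\theta|\lesssim\log L$, the set
\[F_\theta=\{x\in\B:|h_\theta(x)|\ge M^{-9\eta}\}\]
has density at least $M^{-9\eta}$ in $T_p$. Apply Lemma \ref{nik} to $F_\theta$ with $\lambda=M^{-9\eta}$, and call the resulting set $E_\theta$. It contains $T_p$ for every $p\in P_\theta$ satisfying \eqref{coarse}. As $h_\theta$ is $O(\log L)$-Lipschitz,
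\begin{equation}\label{cheb}
\N(E_\theta)\le M^{C\eta}\|h_\theta\|_2^2.
\end{equation}

The Fourier multiplier taking $f$ to $g_{w,\theta}$ is bounded by
\[\min(1,2w^2|\xi|^2)\exp\big(-Mw^2(\xi\cdot v_\theta)^2/2\big).\]
This is $O(M^{-1/4})$ if $w|\xi|\le M^{-1/8}$. For other $\xi$ it is at most $\exp(-M^{1/2}/2)$, unless $|\xi\cdot v_\theta|\le M^{-1/8}|\xi|$. By Plancherel's theorem and \eqref{sigma},
\[\sum_\theta\sigma_\theta\|g_{w,\theta}\|_2^2\lesssim M^{-\gamma/8}L^d.\]
Summing over $w$ and using \eqref{cheb} finishes the proof.
\end{proof}

\section{Proof of Proposition \ref{p2}}\label{s4}
Fix $1\le k<d$, let $m=d-k$, and write points of $\R^d$ as $x=(t,X)\in\R^k\times\R^m$. For $b\in S^{k-1}$ and $V\in\R^m$, consider the segment
\[I(x,b,V)=x+[-R,R](b,V).\]
When $t$ and $b$ are fixed, these segments lie in a common $(m+1)$-plane and are parametrized by $(X,RV)\in\R^{2m}$. The key lemma is the following. Its proof is also given in Section \ref{s5}.

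\begin{lemma}\label{strip}
Let $K\ge2$ and $K^2\le R\le L$, and let $E\subset\B$ be compact. There is a compact set $E^*$ with $\N(E^*)\le(\log L)^C\N(E)$ and the following property. Call $(x,b,V)$ \emph{bad} if $|V|\le d$, $I(x,b,V)\subset E$, and no unit vector $e\in\{0\}\times\R^m$ satisfies
\begin{equation}\label{wide}
I(x,b,V)+[-K,K]e\subset E^*.
\end{equation}
Then for every $t\in\R^k$ and $b\in S^{k-1}$,
\[\N\big(\{(X,RV):((t,X),b,V)\text{ is bad}\}\big)\le(K\log L)^CL^m.\]
\end{lemma}

A \emph{$k$-disc at $p$} is a ball centered at $p$ in an affine $k$-plane containing $\ell_p$. We use Lemma \ref{strip} to raise the dimension of such discs by one.

\begin{lemma}\label{grow}
Let $1\le k<d$, $a\ge1$ and $\eta>0$. There is an integer $\tilde a>a$ such that the following holds when $L\ge M^{\tilde a}$. Let $P\subset[0,L)^d$ be a configuration, and suppose that a compact set $E\subset\B$ contains a $k$-disc of radius $M^{\tilde a}$ at every $p\in P$. Then some compact set $E'\subset\B$ with $\N(E')\le M^\eta\N(E)$ contains a $(k+1)$-disc of radius $M^a$ at all but at most $M^{-a}L^d$ points of $P$.
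\end{lemma}
\begin{proof}
Every $k$-plane is a graph over one of the coordinate $k$-planes, with a slope matrix whose entries lie in $[-1,1]$. We treat each of these finitely many choices separately. So assume that the plane $\Pi_p$ of the disc at $p=(t_p,X_p)$ is parametrized by
\[x_p(t)=\big(t,X_p+V_p(t-t_p)\big),\qquad\|V_p\|\le d.\]
Let $K=M^{a+1}$, and choose $\Lambda=K^C$ so that the last bound in Lemma \ref{strip} is at most $\Lambda L^m$. Put
\[\Lambda_1=K^2\Lambda,\qquad r=(K\Lambda_1^k)^{1/\gamma},\qquad R=r^J,\]
where the integer $J=J(d,a,\eta)$ is chosen below. Choose $\tilde a$ with $M^{\tilde a}\ge MR$. Then $I(x_p(t),b,V_pb)\subset E$ whenever $|t-t_p|\le r$. Let $E^*$ be given by Lemma \ref{strip}.

Call $p$ \emph{exceptional} if, for every $t\in\mathbb Z^k\cap B(t_p,r)$, the triple $(x_p(t),b,V_pb)$ is bad for a set of $b$ of measure at least $1/2$. The bad triples form a $\sigma$-compact set, so all sets and functions below are measurable.

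\emph{Step 1: there are few exceptional points.} A cell is a set $Q=\{t\}\times Q'$, where $t\in\mathbb Z^k$ and $Q'$ is a $1$-cube in $\R^m$. Define
\[\mu(Q,b)=\N\big(\{RV:(x,b,V)\text{ is bad for some }x\in Q\}\big),\qquad\mu(Q)=\int\mu(Q,b)\,db.\]
Lemma \ref{strip} gives $\sum_Q\mu(Q)\lesssim\Lambda L^d$. Call $Q$ heavy if $\mu(Q)>\Lambda_1$, and light otherwise. There are $O(K^{-2}L^d)$ heavy cells. Let $F$ be the set of points of $\B$ within a suitable distance $C$ of a heavy cell.

Suppose that at least half of the points $x_p(t)$, $t\in\mathbb Z^k\cap B(t_p,r)$, lie in heavy cells. Then $F$ has density $\gtrsim1$ in the convex set $x_p(B(t_p,2r))$, which contains $p$. By Lemma \ref{nik} and the separation of $P$, this happens for at most $K^{-1}L^d$ points $p$.

Now fix a light cell $Q=\{t\}\times Q'$. Let $P(Q)$ be the set of exceptional points with $|t-t_p|\le r$ and $x_p(t)\in Q$. For each $p\in P(Q)$, consider the tuples $(b_1,\dots,b_k)$ such that $|\det(b_1,\dots,b_k)|\ge c$ and every $(x_p(t),b_i,V_pb_i)$ is bad. If $c$ is small, they form a set of measure at least $2^{-k-1}$.

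For a given tuple, there are at most $\prod_i\mu(Q,b_i)$ possibilities for the $1$-cubes containing $RV_pb_1,\dots,RV_pb_k$. These cubes determine $V_p$ up to $O(1/R)$. Since $\Pi_p$ meets $Q$ and $r\le R$, Lemma \ref{slab} allows only $O(r^{k-\gamma})$ points $p$ for each possibility. Integrating over the tuples, we get
\[\#P(Q)\lesssim r^{k-\gamma}\mu(Q)^k\le K^{-1}r^k.\]
Each exceptional point not yet counted belongs to $P(Q)$ for $\gtrsim r^k$ light cells, and $O(L^d)$ cells meet $\B$. So there are $O(K^{-1}L^d)$ exceptional points in all, which is acceptable.

\emph{Step 2: the other points have larger discs.} Suppose that $p$ is not exceptional. Then there is $t\in B(t_p,r)$ such that, for at least half of the directions $b$, the segment $I(x_p(t),b,V_pb)$ satisfies \eqref{wide} with some vector $e(b)$. Round $e(b)$ to a $1/K$-net. This gives one unit vector $e\in\{0\}\times\R^m$ and a set $\Omega\subset S^{k-1}$ of measure $\gtrsim K^{-m}$ such that
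\begin{equation}\label{bush}
\dist\big(x_p(t+sb)+\beta e,E^*\big)\le1\qquad(b\in\Omega,\ |s|\le R,\ |\beta|\le K).
\end{equation}
The loss $K^{-m}$ is too large, so we pass to a window of scales in which $\Omega$ is nearly full. Let $n_j$ be the covering number of $\Omega$ by caps of radius $r^{-j}$. Then $n_0\lesssim1$ and $n_J\gtrsim K^{-m}r^{J(k-1)}$. Thus $n_{j+1}\gtrsim K^{-m/J}r^{k-1}n_j$ for some $j<J$. Consequently, the $r^{-j-1}$-neighborhood of $\Omega$ has relative measure $\gtrsim K^{-m/J}$ in some cap $\tau$ of radius $r^{-j}$. (When $k=1$, the cap is a single point of $\Omega$.)

The cone $\{t+sb:b\in\tau,\ 0\le s\le r^{j+1}\}$ has length $r^{j+1}$ and width comparable to $r$. Together with $B(t,2r)$, it lies in a rectangular box $S\subset\R^k$ of comparable volume and of diameter $O(R)$. Let $F'$ be the set of points of $\B$ within a suitable distance $C$ of $E^*$. By \eqref{bush}, $F'$ has density $\gtrsim K^{-m/J}$ in each of the convex sets
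\[x_p(S)+\beta e\subset\B,\qquad|\beta|\le K.\]
Apply Lemma \ref{nik} to $F'$. We obtain a set $E'$, independent of $p$, that contains all of these convex sets and satisfies
\[\N(E')\le(K^{m/J}\log L)^C\N(E)\le M^{\eta/2}\N(E),\]
provided that $J$ is large in terms of $d,a,\eta$. The angle between $e$ and $\Pi_p$ is $\gtrsim1$, and $S\supset B(t_p,K)$. So $E'$ contains the ball of radius $cK\ge M^a$ about $p$ in the plane $\Pi_p+\R e$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p2}]
Put $\alpha_d=a+1$. For $k=d-1,\dots,1$, let $\alpha_k$ be the integer $\tilde a$ given by Lemma \ref{grow} for the parameters $k$, $\alpha_{k+1}$ and $\eta/d$. Take $a'=\alpha_1$. Each $T_p$ is a $1$-disc of radius $M^{\alpha_1}$ at $p$. Apply Lemma \ref{grow} for $k=1,\dots,d-1$ in turn, each time discarding the points at which it fails. At most $dM^{-a-1}L^d$ points are discarded, and the final set contains $B(p,M^a)$ for all the others.
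\end{proof}

\section{Proofs of Lemmas \ref{nik} and \ref{strip}}\label{s5}
Write a vector $q\in\HH^l$ as
\[q=x+y\ii+z\jj+w\kk,\qquad x,y,z,w\in\R^l,\]
and put $q'=(x,y,z)$. We identify $\C$ with $\R+\R\ii$. A continuous real function $u$ is \emph{plurisubharmonic} (psh) if $\zeta\mapsto u(q+a\zeta)$ is subharmonic on its domain in $\HH=\R^4$ for all $q,a\in\HH^l$. Convex functions are psh, and so are maxima and averages of psh functions. For smooth $u$, define a quadratic form in $a\in\R^{4l}$ by
\[H_u(q;a)=\Delta_\zeta u(q+a\zeta)\big|_{\zeta=0}.\]
It is unchanged when $a$ is multiplied on the right by a unit quaternion, and $u$ is psh exactly when $H_u\ge0$. In that case we put $\MA(u)=(\det H_u)^{1/4}$. Up to a constant factor, this is the Moore determinant of the quaternionic Hessian of $u$. We use two published facts.

\begin{enumerate}
\item[(Q1)] (Alesker \cite{A1}.) If $u,v$ are smooth psh functions on a domain and $u-v$ has compact support, then $\int(\MA(u)-\MA(v))=0$.
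\item[(Q2)] (Alesker \cite{A2} for balls; Zhu \cite{Zhu} in general.) Let $\Omega\subset\HH^l$ be an open ellipsoid, and let $F\in C^\infty(\overline\Omega)$ be positive. There is a psh function $u\in C^\infty(\overline\Omega)$ with $\MA(u)=F$ and $u|_{\partial\Omega}=0$.
\end{enumerate}

The first fact gives the usual comparison inequality. If $u,v$ are smooth and psh on $\Omega$, and $\{u<v\}$ is relatively compact in $\Omega$, then
\begin{equation}\label{comp}
\int_{\{u<v\}}\MA(v)\le\int_\Omega\MA(u).
\end{equation}
Indeed, a regularized maximum of $u$ and $v-\varepsilon$ is smooth and psh, equals $u$ on $\{u\ge v\}$, and equals $v-\varepsilon$ on $\{u<v-2\varepsilon\}$. Now apply (Q1) and let $\varepsilon\to0$. Taking $u=|q-q_0|^2/\rho^2-5/2$, we get the Chern--Levine--Nirenberg estimate for smooth psh functions $v$ on $\HH^l$:
\begin{equation}\label{cln}
\int_{B(q_0,\rho)}\MA(v)\le C_l\rho^{2l}\qquad\text{if }|v|\le1\text{ on }B(q_0,2\rho).
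\end{equation}

Let $\mathcal G$ be the compact group generated by the maps $q\mapsto\nu q\nu^{-1}$ with $\nu=\ii$ or $\nu=\cos\phi+\kk\sin\phi$. These maps preserve plurisubharmonicity. The first changes the signs of $z$ and $w$. The others fix $x,w$ and rotate the pair $(y,z)$. Put $L_1=100d^2L$.

\begin{lemma}\label{pot}
For every nonempty compact $E\subset\B$ there is a smooth psh function $U$ on $\HH^d$, independent of $w$ and invariant under $\mathcal G$, such that:
\begin{enumerate}
\item[(i)] $-1\le U\le C|q'|^2/L^2$, and the derivatives of $U$ of orders two and three are $O(1)$. For $|q'|\le L_1+1$ we have $U\le0$ and $|\nabla U|\lesssim1$.
\item[(ii)] $U(q)=-1$ if $q'$ is within distance $1$ of $E\times\{0\}\times\{0\}$.
\item[(iii)] For $0<s\le1$,
\[\N\big(\{x\in\R^d:|x|\le L_1,\ U(x)\le-s\}\big)\lesssim s^{-2d-1}(\log L)^d\N(E).\]
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a smooth positive function $F(q')$ that exceeds $8^d$ within distance $3$ of $E\times\{0\}\times\{0\}$ and has $\int F\,dq'\lesssim\N(E)$. For large $T$, let $u_T\le0$ be given by (Q2) on
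\[\Omega_T=\{|q'|^2/(10L_1)^2+|w|^2/T^2<1\}.\]
Suppose that $q_0'$ is within distance $2$ of $E\times\{0\}\times\{0\}$ and $|w_0|<T/2$. Since $\MA(|q-q_0|^2)=8^d<F$ on $B(q_0,1)$, the function $u_T-|q-q_0|^2$ has no interior maximum in that ball. Hence $u_T(q_0)\le-1$.

Next let $\psi=\log(1+|y|^2+|z|^2)$. Write $q=q_1+q_2\ii$, where $q_1,q_2$ have entries in the field $\R+\R\kk$, so that $q_2=y+z\kk$. In the same notation,
\[(a\zeta)_2=a_1\zeta_2+a_2\bar\zeta_1.\]
Thus $H_\psi(q;a)=4\mathcal L(a_1)+4\mathcal L(a_2)$, where $\mathcal L$ is the complex Levi form of $\log(1+|q_2|^2)$. This form is positive definite. So $\psi$ is psh, and $\MA(\psi)\gtrsim1$ on $Z=\{|y|^2+|z|^2\le1\}$. Let $\kappa=2\sup_{\Omega_T}\psi\lesssim\log L$. The function $v=s(\psi/\kappa-1)$ takes values in $[-s,-s/2]$, and \eqref{comp} gives
\[|Z\cap\{u_T<-s\}|\lesssim(s^{-1}\log L)^d\,T^d\N(E).\]
Consequently
\begin{equation}\label{Lp}
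\int_{Z\cap\Omega_T}\min(1,|u_T|)^{d+1}\lesssim(\log L)^d\,T^d\N(E).
\end{equation}

Put $\Phi=|q'|^2/L_1^2-5$. On $\{|w|<T/2\}$, consider the function equal to $\max(u_T,-1,\Phi)$ for $|q'|\le4L_1$ and to $\Phi$ elsewhere. It is psh because $\Phi>0$ for $|q'|\ge3L_1$. It differs from $\Phi$ by $O(1)$, and it equals $\max(u_T,-1)$ for $|q'|\le2L_1$. Average it over $\mathcal G$ and over translations in $w$ by vectors of $B(0,T/4)$. Then convolve it with a fixed radial mollifier supported in the unit ball.

The resulting psh functions $U_T$, defined for $|w|<T/5$, satisfy (i) and (ii). Each derivative of $U_T-\Phi$ is bounded uniformly in $T$, and $\nabla_wU_T=O(1/T)$. By Jensen's inequality and \eqref{Lp},
\[\int_{\R^d}\max(-U_T(x),0)^{d+1}\,dx\lesssim(\log L)^d\N(E).\]
Let $U$ be a subsequential limit as $T\to\infty$. It has the required symmetries and satisfies (i), (ii) and the last inequality. This inequality and the gradient bound give (iii).
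\end{proof}

For $x,v\in\R^d$, the function $\zeta\mapsto U(x+v\zeta)$ does not depend on the $\kk$-component of $\zeta$. Therefore
\[g_{x,v}(s,s_1,s_2)=U\big(x+v(s+s_1\ii+s_2\jj)\big)\]
is subharmonic on $\R^3$. By $\mathcal G$-invariance, it is also invariant under rotations about the $s$-axis. We will apply the following elementary estimate to it.

\begin{lemma}\label{green}
Let $0<h\le\rho$ and $s>0$, and let $g\le0$ be continuous and subharmonic on $B(0,3\rho)\subset\R^3$. Let $\Gamma\subset B(0,\rho)$ be a compact set of length at least $\lambda\rho$, contained in a line or in a circle of radius $\rho$. If $g\le-s$ within distance $h$ of $\Gamma$, then
\[g\le-\frac{c\lambda s}{\log(2\rho/h)}\quad\text{on }B(0,\rho).\]
\end{lemma}
\begin{proof}
Convolve length measure on $\Gamma$ with the uniform probability measure on $B(0,h)$, and let $G$ be the Green potential of the result in $B(0,3\rho)$. The Green kernel is $O(|x-y|^{-1})$, and it is $\gtrsim1/\rho$ for $x,y\in B(0,2\rho)$. So $G\lesssim\log(2\rho/h)$ everywhere and $G\gtrsim\lambda$ on $B(0,\rho)$. Outside the $h$-neighborhood of $\Gamma$ the function $G$ is harmonic, so $g\le-sG/\sup G$ by the maximum principle.
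\end{proof}

\begin{proof}[Proof of Lemma \ref{nik}]
We may assume that $E\ne\emptyset$. Let $U$ be given by Lemma \ref{pot}. Suppose that $E$ has density at least $\lambda$ in $S$, and let $x\in S$. By polar coordinates in $S$ centered at $x$, there is a segment $x+[0,\rho]v\subset S$, $|v|=1$, in which $E$ has density at least $\lambda/d$. If $\rho\le1$, then $U(x)=-1$. Otherwise Lemma \ref{green}, applied to $g_{x,v}$ with $h=s=1$, gives $U(x)\le-c\lambda/\log L$. By (iii), we can take $E^\lambda=\{x\in\B:U(x)\le-c\lambda/\log L\}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{strip}]
Again let $U$ be given by Lemma \ref{pot}. For a small constant $c_1$, put
\[E^*=\{x\in\R^d:|x|\le L_1,\ U(x)\le-c_1(\log L)^{-2}\}.\]
By (iii), this set has the required size. Fix $t$ and $b$; we may assume that $t\in[-2L,2L]^k$. Define a psh function on $\HH^m$ by
\[u(q)=U(t+Rb\ii,\,q).\]
Suppose that $x=(t,X)$, $|V|\le d$ and $I(x,b,V)\subset E$. We represent this segment by the point $q=X+RV\ii\in\C^m$. Then $u(q)=g_{x,(b,V)}(0,R,0)$. By (ii) and Lemma \ref{green},
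\begin{equation}\label{dip}
u(q)\le-2\varepsilon,\qquad\text{where }\varepsilon=c/\log L.
\end{equation}

Let $\omega$ and $\omega_0$ be standard Gaussian vectors in $\HH^m$ and $\HH$. For a positive semidefinite complex Hermitian $m\times m$ matrix $\Sigma$, put
\[u_\Sigma(\cdot)=\E\,u(\,\cdot+\Sigma^{1/2}\omega).\]
Like $u$, this function is psh, independent of $w$, and invariant under conjugation by $\ii$. Write $\omega=\omega_1+\omega_2\jj$ with independent complex Gaussian vectors $\omega_1,\omega_2$. Since covariances add, for $a\in\C^m$ we have $u_{\Sigma+aa^*}(q)=\E\,u_\Sigma(q+a\omega_0)$. Hence
\begin{equation}\label{heat}
\frac{d}{ds}\Big|_{s=0^+}u_{\Sigma+saa^*}(q)=\tfrac12H_{u_\Sigma}(q;a)\ge0.
\end{equation}
In particular, $u_\Sigma$ is nondecreasing in $\Sigma$.

Put $\kappa=\varepsilon/(2mK^2)$, and choose $\Sigma=\Sigma(q)$ to minimize
\[u_\Sigma(q)-\kappa\tr\Sigma\qquad\text{subject to }\Sigma\ge0,\quad\tr\Sigma\le2mK^2.\]
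We show that a minimizer of maximal trace produces a strip, and that other minimizers occur for few points $q$.

\emph{Case 1: $\tr\Sigma=2mK^2$.} Comparing with $\Sigma=0$ and using \eqref{dip}, we get $u_\Sigma(q)\le-\varepsilon$. The top eigenvalue of $\Sigma$ is at least $2K^2$, so $aa^*\le\Sigma$ for some $a\in\C^m$ with $|a|=\sqrt2K$. Multiplying $a$ by $\ii$ if necessary, we may assume that $|\re a|\ge K$. The subharmonic function $\varphi(\zeta)=u(q+a\zeta)$ satisfies $\E\,\varphi(\omega_0)\le-\varepsilon$.

Let $|\zeta|\le1$. The density of $\zeta+\sqrt2\omega_0$ is at least a constant times that of $\omega_0$. By (i), the positive part $\varphi_+$ vanishes on $B(0,L^{1/2})$ and grows at most quadratically. The sub-mean value inequality therefore gives
\begin{equation}\label{pointwise}
\varphi(\zeta)\le\E\,\varphi(\zeta+\sqrt2\omega_0)\le-c\,\E\,\varphi_-(\omega_0)+O(e^{-cL})\le-c\varepsilon/2.
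\end{equation}
Now take $\zeta\in\C$ with $|\zeta|\le1$, and write $q+a\zeta=X'+RV'\ii$. Consider $g=g_{(t,X'),(b,V')}$. By \eqref{pointwise} and rotation invariance, $g\le-c\varepsilon/2$ on the circle $\{s=0,\ s_1^2+s_2^2=R^2\}$. By (i), $g\le-c\varepsilon/4$ within a distance comparable to $\varepsilon$ of this circle. If $c_1$ is small, Lemma \ref{green} shows that $I((t,X'),b,V')\subset E^*$. Finally,
\[X'+sV'=X+sV+\re\big(a\zeta(1-\ii s/R)\big).\]
Given $|s|\le R$ and $\beta\in[-1,1]$, choose $\zeta=\beta/(1-\ii s/R)$. We obtain \eqref{wide} with $e=(0,\re a)/|\re a|$. So $(x,b,V)$ is not bad.

\emph{Case 2: $\tr\Sigma<2mK^2$.} By minimality and \eqref{heat},
\begin{equation}\label{hess}
H_{u_\Sigma}(q;a)\ge2\kappa|a|^2
\end{equation}
for all $a\in\C^m$. Conjugation by $\ii$ fixes $q$ and $u_\Sigma$, and it maps $a_1+a_2\jj$ to $a_1-a_2\jj$ for $a_1,a_2\in\C^m$. So the cross term in the quadratic form vanishes, and
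\[H_{u_\Sigma}(q;a_1+a_2\jj)=H_{u_\Sigma}(q;a_1)+H_{u_\Sigma}(q;a_2).\]
Thus \eqref{hess} holds for all $a\in\HH^m$.

By (i), the form $H_{u_\Sigma}(q;\cdot)$ is an $O(1)$-Lipschitz function of $(q,\Sigma^{1/2})$. Fix a $c\kappa$-net in the set of admissible matrices $\Sigma^{1/2}$. It has at most $(K\log L)^C$ elements. For some $\Sigma_0^{1/2}$ in the net,
\begin{equation}\label{mass}
\MA(u_{\Sigma_0})\ge\kappa^m\quad\text{on }\{\tilde q:|\tilde q'-q'|\le c\kappa,\ |\tilde w|\le R\}.
\end{equation}
Here we used that $u_{\Sigma_0}$ is independent of $w$. The set in \eqref{mass} has volume $\gtrsim\kappa^{3m}R^m$, and the sets belonging to $1$-separated points $q$ are disjoint.

All the points $q$ under consideration lie in $O((L/R)^m)$ balls of radius $R$. By (i), $|u_{\Sigma_0}|\lesssim1$ on the concentric balls of radius $6R$. So \eqref{cln}, with $\rho=3R$, shows that each of these balls contains $O(\kappa^{-4m}R^m)$ points $q$ that are $1$-separated and satisfy \eqref{mass} for a given $\Sigma_0$. Summing over the balls and over the net, we find that the points $q$ in Case 2 meet at most $(K\log L)^CL^m$ unit cubes. Every bad triple falls under Case 2, and the lemma follows.
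\end{proof}

\end{document}
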